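\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\title{The classification of Abelian and bielliptic ball quotients, and K3 and ruled ball quotient compactifications}
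\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We classify the finite volume complex hyperbolic $2$-manifolds that are birational to an Abelian or bielliptic surface. Each comes from one of two explicit periodic line arrangements in $\C^2$, and all of them are arithmetic. We deduce the exact volume spectrum for each of the seven types of bielliptic surface; type $\Z/6$ never occurs. We also show that a smooth toroidal compactification of a ball quotient can be birational to a K3 surface, answering a question of Di Cerbo and Stover, and that it can be ruled over an elliptic curve. Finally, we determine which classes of the Kodaira--Enriques classification contain the compactification of a complex hyperbolic manifold.
\end{abstract}

\section{Introduction}\label{sec:Intro}

Let $\B^2$ be the complex hyperbolic plane with holomorphic sectional curvature $-1$. By a \emph{ball quotient} we always mean a manifold $M=\B^2/\Gam$, where $\Gam\subset\PU(2,1)$ is a torsion-free lattice. Its volume is $\frac83\pi^2e(M)$, where $e$ is the Euler number. Compact ball quotients are of general type. A noncompact one is quasiprojective, and when the parabolic elements of $\Gam$ are rotation-free, for instance when $\Gam$ is neat, it has a \emph{smooth toroidal compactification} obtained by adding one elliptic curve at each cusp. The problem of classifying the compactifications that are not of general type is posed in \cite{DS17}.

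Examples birational to Abelian surfaces were found by Hirzebruch \cite{Hir} over the Eisenstein integers and by Holzapfel \cite{Hol04} over the Gaussian integers. Momot \cite{Mom} asserted that every irregular example of nonpositive Kodaira dimension is birational to an Abelian surface. Di Cerbo and Stover disproved this. They classified the smooth toroidal compactifications of Euler number one, finding bielliptic examples of types $\Z/3$ and $(\Z/3)^2$ \cite{DS18}. They then constructed bielliptic examples of every possible volume \cite{DS17}, and realized four more of the seven bielliptic types \cite{DS19}. Our first result describes all Abelian and bielliptic examples, with no hypothesis on the volume or on the cusps.

Let $\rho=e^{2\pi i/3}$, and consider two collections of affine lines in $\C^2$:
\begin{align*}
\cH:&\quad \ell(w,z)\in\Z[\rho], &&\ell\in\Big\{z,\ \frac{w-\rho^kz}{1-\rho}\ :\ 0\le k\le2\Big\},\\
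\cG:&\quad \ell(w,z)\in1+(1+i)\Z[i], &&\ell\in\big\{(1+i)w,\ (1+i)z,\ w-i^kz\ :\ 0\le k\le 3\big\}.
\end{align*}
These are the lifts to $\C^2$ of the configurations of Hirzebruch and Holzapfel. For $\cA\in\{\cH,\cG\}$, let $\Aut(\cA)$ be the group of complex affine transformations preserving $\cA$. Given a torsion-free subgroup $\Pi\subset\Aut(\cA)$ of finite index, blow up all intersection points of the lines, remove the proper transforms of the lines, and divide by $\Pi$. Call the result $M(\cA,\Pi)$.

\begin{thm}\label{thm:Class}
The ball quotients birational to an Abelian or bielliptic surface are exactly the surfaces $M(\cA,\Pi)$ with $\cA\in\{\cH,\cG\}$. The ball quotient determines $\cA$ and the conjugacy class of $\Pi$ in $\Aut(\cA)$. In particular, every such ball quotient has a smooth toroidal compactification, and its lattice is arithmetic, commensurable with the Picard modular group of $\Q(\sqrt{-3})$ if $\cA=\cH$ and of $\Q(i)$ if $\cA=\cG$.
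\end{thm}

This gives the sharp form of \cite[Thm.\ 1.1]{DS17} and \cite[Thm.\ 1.4]{DS19}.

\begin{thm}\label{thm:Types}
There is a ball quotient of volume $\frac83\pi^2n$ birational to a bielliptic surface of a given type if and only if $n$ appears in the corresponding row below. The last column gives the arrangement from which all examples of that type arise.
\[
\begin{array}{l|l|c}
\text{type} & n & \cA\\ \hline
\Z/3,\ (\Z/3)^2 & 1,2,3,\dots & \cH\\
\Z/2,\ (\Z/2)^2,\ \Z/4,\ \Z/4\times\Z/2 & 3,6,9,\dots & \cG\\
\Z/6 & \text{none} & -
\end{array}
\]
\end{thm}

We next turn to the other surfaces of nonpositive Kodaira dimension. The introduction of \cite{DS19} leaves open whether a smooth toroidal compactification can be birational to a K3 surface. We also know of no earlier example with Kodaira dimension $-\infty$.

\begin{thm}\label{thm:New}
\begin{enumerate}
\item Let $\Gam(\sqrt{-7})$ be the principal congruence subgroup of level $\sqrt{-7}$ in the Picard modular group of $\Q(\sqrt{-7})$. The smooth toroidal compactification of $\B^2/\Gam(\sqrt{-7})$ is a K3 surface blown up $24$ times.
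\item For every $k\ge1$ there is a ball quotient of volume $8\pi^2k$ whose smooth toroidal compactification is birationally ruled over an elliptic curve.
\end{enumerate}
\end{thm}

The lattice in (1) is not new. D\v{z}ambi\'c \cite{Dz} computed its Chern numbers and had to exclude it from his theorem that neat principal congruence quotients of odd level are of general type. Deraux also studied it \cite{Der}. What we add is the birational type. The surfaces in (2) come from a quotient of the elliptic modular surface of level six, whose relation to the ball goes back to Livn\'e \cite{Liv}. They show that the assertion of \cite{Mom} fails in negative Kodaira dimension as well.

Kasparian and Kotzev \cite{KK} proved that each of the eight Kodaira--Enriques classes contains a quotient of $\B^2$ by a lattice, where the lattice is allowed to have torsion. For manifolds we obtain the following complete list.

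\begin{thm}\label{thm:List}
There are ball quotients birational to surfaces of each of the following kinds: rational, ruled over an elliptic curve, K3, Enriques, Abelian, bielliptic of any type other than $\Z/6$, properly elliptic, and of general type. No ball quotient is birational to a bielliptic surface of type $\Z/6$ or to a ruled surface over a curve of genus at least two.
\end{thm}

Our rational and Enriques examples have parabolic elements with nontrivial rotation. We do not know whether those two classes contain \emph{smooth} toroidal compactifications. Every other class in the list does.

The main tool for Theorem \ref{thm:Class} is a rigidity theorem for periodic line arrangements in $\C^2$ whose intersection points are all quadruple. That ball quotients with smooth toroidal compactifications lead to such arrangements is due to Holzapfel \cite{Hol04} and Di Cerbo--Stover \cite[Thm.\ 1.3]{DS19}. We first find a flat metric in which the four lines through each point are balanced. This adapts the tight frame method that de Borbon and Panov \cite{dBP} use for hyperplane arrangements. We then study a closest point-line pair, as in Kelly's proof of the Sylvester--Gallai theorem \cite{Cox}. See \cite{EPS} for a different extremal argument over $\C$.

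Section \ref{sec:Prelim} recalls the necessary background and describes $\cH$ and $\cG$. Theorems \ref{thm:Class}, \ref{thm:Types} and \ref{thm:New} are proved in \S\ref{sec:Class}, \S\ref{sec:Types} and \S\ref{sec:New}, respectively. The examples that complete Theorem \ref{thm:List} are in \S\ref{sec:List}.

\section{Preliminaries}\label{sec:Prelim}

\subsection{Compactifications and uniformization}\label{ssec:Ball}

See \cite{Ash, HolB, Mok} for the following facts. Let $M$ be a noncompact ball quotient, let $X$ be the minimal resolution of its Baily--Borel compactification, and set $D=X\ssm M$. Over a cusp with rotation-free stabilizer, $D$ is a smooth elliptic curve. Over any other cusp, all components of $D$ are rational. By minimality $D$ contains no $(-1)$-curve. Biholomorphisms between ball quotients extend to these compactifications. Since $M$ is covered by a bounded domain, every holomorphic map $\C\to M$ is constant.

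If all components of $D$ are elliptic, then $X$ is the smooth toroidal compactification. In that case $K_X+D$ is nef and big, it has degree zero on each component of $D$, and proportionality \cite{Mum} gives
\begin{equation}\label{eq:BMY}
K_X\cdot(K_X+D)=(K_X+D)^2=3e(X)=3e(M).
\end{equation}
We use the converse in the following form.

\begin{thm}[\cite{Kob, TY}]\label{thm:Unif}
Let $D$ be a nonempty disjoint union of smooth elliptic curves on a smooth projective surface $X$. Suppose that $(K_X+D)^2=3e(X)>0$ and that $(K_X+D)\cdot C>0$ for every irreducible curve $C\not\subset D$. Then $X\ssm D$ is a ball quotient with smooth toroidal compactification $X$.
\end{thm}

\subsection{Bielliptic surfaces}

By the theorem of Bagnera and de Franchis \cite[Ch.\ VI]{Bea}, a bielliptic surface is a quotient $(F\times E)/K$ of a product of elliptic curves. Here $K$ acts faithfully on both factors, by translations on $E$ and with $F/K\cong\pp^1$. The group $K$ is the \emph{type} of the surface, and it is one of the seven groups in Theorem \ref{thm:Types}.

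The Abelian and bielliptic surfaces are exactly the free quotients of Abelian surfaces by finite groups. Thus they have the form $\C^2/\Pi$ for a group $\Pi$ of affine maps, and they contain no rational curves. In the bielliptic case the linear parts of the elements of $\Pi$ form a cyclic group. It is generated by an element whose eigenvalues are $1$ and a primitive $r^{th}$ root of unity, where $r\in\{2,3,4,6\}$ is the exponent of $K$.

\subsection{The two arrangements}\label{ssec:Arr}

A \emph{periodic arrangement} is a set of affine lines in $\C^2$, not all parallel, that is the preimage of a finite union of elliptic curves on a complex torus. A \emph{vertex} is a point lying on at least two of the lines.

A Hermitian metric on $\C^2$ identifies the set $\pp^1$ of directions of lines with the unit sphere in $\R^3$, and $\mathrm U(2)$ acts on this sphere through all of $\mathrm{SO}(3)$. If lines $L$ and $L'$ have directions $\nu$ and $\nu'$, the angle $\phi$ between them satisfies
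\begin{equation}\label{eq:Angle}
\sin^2\phi=\tfrac12\big(1-\langle\nu,\nu'\rangle\big),\qquad
\dist(x,L')=|x-p|\sin\phi\quad(x\in L,\ p\in L\cap L').
\end{equation}

We treat $\cH$ and $\cG$ together, using the following notation.
\[
\begin{array}{c|c|c|c|c|c}
\cA & R & \theta & \text{metric} & d & \sin^2\alpha\\ \hline
\cH & \Z[\rho] & 1-\rho & |w|^2+2|z|^2 & \sqrt2 & 2/3\\
\cG & \Z[i] & 1+i & |w|^2+|z|^2 & 1/\sqrt2 & 1/2
\end{array}
\]
Each of the linear forms $\ell$ defining $\cA$ has norm $1/d$, so the distance from $x$ to the line $\ell=c$ is $d\,|\ell(x)-c|$. The directions of $\cH$ form a regular tetrahedron, and those of $\cG$ form a regular octahedron. In both cases an edge of the polyhedron joins two directions making the angle $\alpha$. Set
\[
\Lam=\{(w,z)\in R^2\ :\ w\equiv z \bmod\theta\}.
\]

\begin{lem}\label{lem:Models}
Let $\cA\in\{\cH,\cG\}$.
\begin{enumerate}
\item $\cA$ is periodic, and the translation subgroup of $\Aut(\cA)$ is $\Lam$. It has finite index, and the linear part of any element of $\Aut(\cA)$ preserves $\Lam$ and has determinant in $R^\times$.
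\item Each vertex lies on exactly four lines. Their directions form a regular tetrahedron for $\cH$ and a square on a great circle for $\cG$. The vertices form one $\Lam$-orbit for $\cH$ and three for $\cG$.
\item The vertices on any line form a translate of $Rv$ for a vector $v$ with $|v|\sin\alpha=d$. We call two vertices on the line \emph{neighbors} if they differ by an element of $R^\times v$.
\item For each vertex $x$, the incidence graph between the neighbors of $x$ and the lines of $\cA$ at distance $d$ from $x$ is connected.
\end{enumerate}
\end{lem}

\begin{proof}
Set $I=R$ for $\cH$ and $I=\theta R$ for $\cG$. Then $\Lam$ is the set of points at which all the forms take values in $I$, and $\ell(\Lam)=I$ for each form $\ell$. Hence $\Lam$ is the translation subgroup, and it is transitive on the lines in each direction. The directions are defined over the fraction field of $R$, so $\cA$ is periodic. The linear part of a symmetry preserves the $R$-lattice $\Lam$, so its determinant is a unit. It also permutes at least four directions, so there are only finitely many linear parts. This proves (1). Below, $\epsilon$ and $\epsilon'$ range over $R^\times$.

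\emph{The arrangement $\cH$.} Any two of the four forms identify $\Lam$ with $R^2$. Thus $\Lam$ is the vertex set, and (2) and (3) follow. The neighbors of $0$ are the points $(\theta\epsilon,0)$ and $(\rho^k\epsilon,\epsilon)$. The lines at distance $d$ from $0$ are the lines $\ell=\epsilon$, and each contains three neighbors. The line $w-z=\theta\epsilon$ contains the neighbors
\[
(\theta\epsilon,0),\qquad(-\rho\epsilon,-\epsilon),\qquad(\epsilon,\rho\epsilon).
\]
So every neighbor is connected to some line $z=\epsilon$, and the lines $z=-\epsilon$ and $z=\rho\epsilon$ are connected to each other. Since $-\rho$ generates $R^\times$, this proves (4).

\emph{The arrangement $\cG$.} The maps $(w,z)\mapsto(iw,z)$ and $(w,z)\mapsto\theta^{-1}(w+z,w-z)$ permute the six forms up to units, and the group they generate is transitive on them. So $\Aut(\cG)$ is transitive on lines. On the line $\theta z=1$ the vertices are the points with $w\in\theta^{-1}+R$. Each lies also on one line $\theta w=c$ and on two lines $w-i^kz=c'$, whose exponents $k$ have the same parity. These vertices form two orbits under the stabilizer $\theta R\times\{0\}$ of the line in $\Lam$, and the first map above exchanges the two orbits. Hence $\Aut(\cG)$ is transitive on vertices, there are $6\cdot2/4=3$ orbits of vertices under $\Lam$, and (2) and (3) hold.

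It suffices to check (4) at $x=(1,0)$, which lies on the four lines $w-i^kz=1$. The lines at distance $d$ from $x$ are $\theta(w-1)=\epsilon$ and $\theta z=\epsilon'$. The neighbors of $x$ are their sixteen intersection points $x+\theta^{-1}(\epsilon,\epsilon')$, so the graph is connected.
\end{proof}

\section{Proof of Theorem \ref{thm:Class}}\label{sec:Class}

\subsection{From ball quotients to arrangements}

\begin{lem}\label{lem:Reduce}
Let $M$ be a ball quotient birational to an Abelian or bielliptic surface $Y=\C^2/\Pi$. Then there is a $\Pi$-invariant periodic arrangement $\cL$ such that $X$ is the blowup of $Y$ at the images of the vertices and $D$ is the proper transform of the image of $\cL$. If $m_p$ is the number of lines through the vertex $p$, then $\sum(m_p-4)=0$, the sum being over the vertices modulo $\Pi$.
\end{lem}

\begin{proof}
Since $M$ is not of general type, it is noncompact. Let $(X,D)$ be as in \S\ref{ssec:Ball} and let $\pi:X\to Y$ be the map to the minimal model. It contracts every rational curve and no elliptic curve. A holomorphic map from an elliptic curve to $Y$ lifts to an affine map $\C\to\C^2$. Therefore the elliptic components of $D$ determine a locally finite $\Pi$-invariant set $\cL$ of lines.

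Suppose that some fiber $\pi^{-1}(y)$ is reducible. Near this fiber, $D$ is contained in the union of the fiber and the transforms of the lines through $y$. This union has normal crossings as soon as $y$ has been blown up once. Consequently the last exceptional curve $E$ created over $y$ meets the rest of the union in at most two points. As $E$ is a $(-1)$-curve, it is not contained in $D$. Then $M$ contains a copy of $\C^*$, which is impossible.

Thus $\pi$ is the blowup of $n$ distinct points, and the only rational curves on $X$ are its exceptional curves $E_1,\dots,E_n$. These are $(-1)$-curves, so $D$ has no rational component. Hence $X$ is a smooth toroidal compactification and $n=e(M)>0$. Every vertex is blown up, since $D$ is smooth. Conversely, each $E_j$ meets $D$ in at least three points, so it lies over a vertex. Finally, $K_X$ is numerically equivalent to $\sum E_j$, so \eqref{eq:BMY} reads $\sum(m_p-1)=3n$.
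\end{proof}

\subsection{A balanced metric}

\begin{prop}\label{prop:Balance}
Let $\cL$ be a periodic arrangement, lifted from a torus $A$. There is a Hermitian metric on $\C^2$ for which
\[
\sum_{p}\Big(m_p(m_p-4)+3|\sigma_p|^2\Big)\le0.
\]
Here $p$ runs over the images of the vertices in $A$, and $\sigma_p\in\R^3$ is the sum of the directions of the lines through $p$.
\end{prop}

\begin{proof}
Write $A=\C^2/\Omega$, and let $C_1,\dots,C_t$ be the elliptic curves on $A$. Each $C_j$ is a fiber of a map $A\to\C/\ell_j(\Omega)$ given by a linear form $\ell_j$. Scale $\ell_j$ so that the target has area one. Then $C_j$ is Poincar\'e dual to the pullback of the area form. We use the metric $\sum_j|\ell_j|^2$, which is positive definite because the lines are not all parallel.

Let $V$ be the volume of $A$, let $a_j=\|\ell_j\|^2$, let $\nu_j$ be the direction of $C_j$, and put $s_{jk}=\frac12(1-\langle\nu_j,\nu_k\rangle)$. Taking determinants in a unitary basis, we have
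\[
C_j\cdot C_k=V|\det(\ell_j,\ell_k)|^2=Va_ja_ks_{jk}.
\]
If $P_j$ is the orthogonal projection with kernel $\ker\ell_j$, the choice of metric says that $\sum a_jP_j=\mathrm{Id}$. The trace and the trace-free part of this identity are
\[
\sum a_j=2,\qquad\sum a_j\nu_j=0.
\]
The symmetric $3\times3$ matrix $T=\sum a_j\nu_j\nu_j^{\mathsf T}$ has trace $2$, so $\operatorname{tr}(T^2)\ge\frac43$. Summing over all ordered pairs, we get
\[
\sum_{j,k}a_ja_ks_{jk}=2,\qquad
\sum_{j,k}a_ja_ks_{jk}^2=\tfrac14\big(4+\operatorname{tr}(T^2)\big)\ge\tfrac43.
\]
Distinct curves $C_j$ meet transversally and $s_{jj}=0$. Counting intersections vertex by vertex therefore gives
\begin{align*}
\sum_pm_p(m_p-1)&=\sum_{j,k}C_j\cdot C_k=2V,\\
\sum_p\tfrac12\big(m_p^2-|\sigma_p|^2\big)&=\sum_p\ \sum_{C_j,C_k\ni p}s_{jk}=\sum_{j,k}(C_j\cdot C_k)s_{jk}\ge\tfrac43V.
\end{align*}
Eliminating $V$ proves the proposition.
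\end{proof}

\subsection{Rigidity of the arrangement}

\begin{lem}\label{lem:Sphere}
Let $\nu_1,\dots,\nu_4,u$ be unit vectors in $\R^3$ with $\sum\nu_j=0$ and $\langle u,\nu_j\rangle\ge\langle\nu_j,\nu_k\rangle$ for all $j\ne k$. Then either the $\nu_j$ form a regular tetrahedron and $u$ is one of them, or they form a square orthogonal to $u$.
\end{lem}

\begin{proof}
For $k=2,3,4$ set $g_k=\langle\nu_1,\nu_k\rangle$ and $f_k=\nu_1+\nu_k$. Since $\sum\nu_j=0$, complementary pairs of vectors have equal inner products, and $g_2+g_3+g_4=-1$. It follows that the $f_k$ are mutually orthogonal. Write $\max g_k=-\eta$. Then
\[
\eta\le\tfrac13,\qquad|f_k|^2=2+2g_k\ge4\eta.
\]
The numbers $x_j=\langle u,\nu_j\rangle$ satisfy $x_j\ge-\eta$ and $\sum x_j=0$. In particular $\eta\ge0$.

If $\eta=0$, then all the $\nu_j$ lie in the plane $u^\perp$, so one of the three orthogonal vectors $f_k$ vanishes. The $g_k$ are then $-1,0,0$ in some order, and the $\nu_j$ form a square.

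If $\eta>0$, then the $f_k$ are an orthogonal basis. The point $(x_1,\dots,x_4)$ lies in the simplex whose vertices are the permutations of $(3\eta,-\eta,-\eta,-\eta)$. Hence
\[
1=\sum_{k=2}^4\frac{(x_1+x_k)^2}{|f_k|^2}\le\frac1{4\eta}\sum_{k=2}^4(x_1+x_k)^2=\frac1{4\eta}\sum_{j=1}^4x_j^2\le\frac{12\eta^2}{4\eta}=3\eta\le1.
\]
Equality holds throughout. So $\eta=\frac13$, every $g_k$ equals $-\frac13$, and $(x_1,\dots,x_4)$ is a vertex of the simplex. Thus some $x_j$ equals $1$, that is, $u=\nu_j$.
\end{proof}

\begin{thm}\label{thm:Rigid}
Let $\cL$ be a periodic arrangement, lifted from a torus $A$, with $\sum(m_p-4)=0$, the sum being over the vertices in $A$. Then $\cL$ is affinely equivalent to $\cH$ or $\cG$.
\end{thm}

\begin{proof}
Subtracting $4\sum(m_p-4)$ from the inequality in Proposition \ref{prop:Balance} gives
\[
\sum_p\big((m_p-4)^2+3|\sigma_p|^2\big)\le0.
\]
So every vertex lies on exactly four lines, whose directions sum to zero.

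\medskip\noindent\emph{Step 1: closest pairs.} By periodicity, there is a least distance $\delta>0$ between a vertex and a line of $\cL$ not containing it. Call a pair $(p,L)$ at distance $\delta$ a \emph{closest pair}. Given such a pair, let $L_1,\dots,L_4$ be the lines through $p$, with directions $\nu_j$, and let $u$ be the direction of $L$. If $L_j$ is not parallel to $L$, they meet at a vertex $q_j\neq p$, and for $k\ne j$ equation \eqref{eq:Angle} gives
\[
\delta\le\dist(q_j,L_k)=\delta\,\frac{\sin\angle(L_j,L_k)}{\sin\angle(L_j,L)}.
\]
Thus $\langle u,\nu_j\rangle\ge\langle\nu_j,\nu_k\rangle$. This inequality is trivial if $L_j$ is parallel to $L$. So Lemma \ref{lem:Sphere} applies to \emph{every} closest pair.

Fix one closest pair $(p,L)$. In the tetrahedral case let $\cA=\cH$. After applying a similarity, we may assume that the metric is that of $\cH$, that $p=0$, that the $L_j$ are the lines of $\cH$ through $0$, and that $L$ is the line $z=1$. In the square case let $\cA=\cG$. We may likewise assume that the metric is that of $\cG$, that $p=(1,0)$, that the $L_j$ are the lines of $\cG$ through $p$, and that $L$ is the line $\theta z=1$. In both cases $\delta=d$.

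\medskip\noindent\emph{Step 2: $\cA\subset\cL$.} Call a vertex $x$ of $\cA$ \emph{good} if the four lines of $\cA$ through $x$ belong to $\cL$, and some line of $\cA$ at distance $d$ from $x$ also belongs to $\cL$. The vertex $p$ is good. We claim that all neighbors of a good vertex $x$ are good.

Let $N\in\cA\cap\cL$ be at distance $d$ from $x$, let $y\in N$ be a neighbor of $x$, and let $N'$ be the line through $x$ and $y$. Since $|x-y|\sin\alpha=d$, the lines $N$ and $N'$ meet at angle $\alpha$. Choose a line $N''$ of $\cA$ through $x$ making the angle $\alpha$ with $N'$. Then $y$ is a vertex of $\cL$ and $\dist(y,N'')=d$, so $(y,N'')$ is a closest pair. By Step 1, the directions of $\cL$ at $y$ form a regular tetrahedron or a square.

These directions include those of $N$ and $N'$, whose inner product is $-\frac13$ if $\cA=\cH$ and $0$ if $\cA=\cG$. This inner product decides which of the two figures occurs, and either figure is determined by one of its edges. By Lemma \ref{lem:Models}(2), $\cL$ and $\cA$ therefore have the same lines through $y$. Hence $y$ is good. In particular, every line of $\cA$ through $y$ at distance $d$ from $x$ belongs to $\cL$, and we can repeat the argument with any of them in place of $N$. The claim now follows from Lemma \ref{lem:Models}(4).

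By the claim and Lemma \ref{lem:Models}(3), all vertices of $\cA$ on $L_1,\dots,L_4$ are good. Every line of $\cA$ passes through one of these vertices, so $\cA\subset\cL$.

\medskip\noindent\emph{Step 3: $\cL\subset\cA$.} A line of $\cL\ssm\cA$ would meet some $N\in\cA$ at a point $x$. Since $m_x=4$, the point $x$ is not a vertex of $\cA$. Every complex number is at distance less than one from $R$, so there is a vertex $y\in N$ of $\cA$ with $0<|x-y|<|v|$, where $v$ is as in Lemma \ref{lem:Models}(3). A line of $\cA$ meeting $N$ at $y$ with angle $\alpha$ then has distance $|x-y|\sin\alpha<d$ from $x$. This distance is positive, contradicting the minimality of $\delta=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Class}]
Let $M$ be birational to an Abelian or bielliptic surface $\C^2/\Pi$. Apply Lemma \ref{lem:Reduce}, and then apply Theorem \ref{thm:Rigid} on the torus defined by the translation subgroup of $\Pi$. After an affine change of coordinates, $\cL=\cA\in\{\cH,\cG\}$. Then $\Pi$ is a torsion-free cocompact subgroup of the discrete group $\Aut(\cA)$, so it has finite index, and $M=M(\cA,\Pi)$.

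Conversely, let $\Pi\subset\Aut(\cA)$ be torsion-free of finite index. It acts freely on $\C^2$, and $Y=\C^2/\Pi$ is Abelian or bielliptic. Let $X$ be the blowup of $Y$ at its $n$ vertices, with exceptional curves $E_j$. The proper transform $D$ of the image of $\cA$ is a disjoint union of smooth elliptic curves. We have $(K_X+D)\cdot E_j=3$, and so $(K_X+D)^2=3n=3e(X)$. The image of $D$ in $Y$ is ample, so any irreducible curve not contained in $D+\sum E_j$ meets this divisor, which is numerically equivalent to $K_X+D$. By Theorem \ref{thm:Unif}, $M(\cA,\Pi)$ is a ball quotient.

A biholomorphism between two such ball quotients extends to their compactifications and descends to their minimal models. It then lifts to an affine map of $\C^2$ that matches the arrangements and conjugates the groups. Since $\cH$ and $\cG$ have different numbers of directions, this proves the uniqueness statement.

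Finally, $M(\cA,\Pi)$ and $M(\cA,\Lam)$ have the common finite cover $M(\cA,\Pi\cap\Lam)$, so each arrangement gives a single commensurability class. Hirzebruch's example has four directions and is a Picard modular surface for $\Q(\sqrt{-3})$ \cite{Hol86}. Holzapfel's has six directions and is a Picard modular surface for $\Q(i)$ \cite{Hol04}.
\end{proof}

\section{Proof of Theorem \ref{thm:Types}}\label{sec:Types}

Suppose that $\C^2/\Pi$ is bielliptic, with $\Pi\subset\Aut(\cA)$. Let $g$ generate the group of linear parts of $\Pi$, and let $r$ be its order. Then $\det g$ is a primitive $r^{th}$ root of unity, and it lies in $R^\times$ by Lemma \ref{lem:Models}(1).

If $\cA=\cG$, it follows that $r\in\{2,4\}$. The Euler number $n$ is the number of $\Pi$-orbits of vertices, so
\[
rn=3\,[\Lam:\Pi\cap\Lam].
\]
Hence $3$ divides $n$.

If $\cA=\cH$, then $g$ permutes the four directions $w/z=\infty,1,\rho,\rho^2$. The stabilizer of this set in $\mathrm{PGL}_2(\C)$ is the alternating group $A_4$, so the permutation is even. Any two of the four forms identify $\Lam$ with $R^2$, so the four directions reduce to the four points of $\pp(\Lam/\theta\Lam)=\pp^1(\F_3)$. An element of $\mathrm{GL}_2(\F_3)$ permutes these points evenly exactly when its determinant is $1$. Thus $\det g\equiv1\bmod\theta$, which forces $r=3$.

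This proves all the restrictions in the table, including the absence of type $\Z/6$. It remains to realize the listed values. Let $\zeta$ be a primitive $r^{th}$ root of unity, where $r=3$ for $\cH$ and $r\in\{2,4\}$ for $\cG$. Then $(w,z)\mapsto(\zeta w,z)$ preserves $\cA$, and $\zeta\equiv1\bmod\theta$. For $k\ge1$, let $\Pi\subset\Aut(\cA)$ be generated by the translations in $\theta R\times\{0\}$ and one of the following pairs:
\begin{align*}
\text{(i)}\quad&a(w,z)=(\zeta w+1,\ z+1),&&b(w,z)=(w,\ z+k\theta);\\
\text{(ii)}\quad&a(w,z)=(\zeta w,\ z+k\theta),&&b(w,z)=(w+1,\ z+1).
\end{align*}
In each case $a$ and $b$ normalize $\theta R\times\{0\}$ and commute modulo it. So $\Pi$ is an extension of $\Z+k\theta\Z$, which acts on $z$ by translations, by $\theta R\times\{0\}$. In particular, it acts freely and cocompactly. Since $R=\Z+\theta\Z$, the covolume of $\Pi$ is $k$ times that of $\Lam$. By Lemma \ref{lem:Models}(2), $M(\cA,\Pi)$ has Euler number $k$ for $\cH$ and $3k$ for $\cG$.

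The type of $\C^2/\Pi$ is the group generated by the action of $a$ and $b$ on $F=\C/\theta R$. In case (i) this is $\Z/r$. In case (ii) it is $\Z/r\times R/\theta R$, which gives $(\Z/3)^2$, $(\Z/2)^2$ and $\Z/4\times\Z/2$. The proof is complete. \qed

\begin{rem}
The group of linear parts of $\Pi$ has order at most three for $\cH$ and at most four for $\cG$, so it is never transitive on the directions. Thus every ball quotient in Theorem \ref{thm:Class} has at least two cusps. The two-cusped family of \cite[Thm.\ 1.4]{DS17} therefore has the fewest cusps possible for a bielliptic example.
\end{rem}

\section{Proof of Theorem \ref{thm:New}}\label{sec:New}

\subsection{A K3 surface}

Let $\cO_7$ be the ring of integers of $\Q(\sqrt{-7})$, and let $\Gam=\SU(J,\cO_7)$, where $J$ is the antidiagonal $3\times3$ matrix with entries $1$. Since $\cO_7$ has an element of trace one, $J$ is equivalent over $\cO_7$ to $\mathrm{diag}(1,1,-1)$. The group $\Gam$ has trivial center and exactly one cusp \cite{Der}.

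Let $\Gam'=\Gam(\sqrt{-7})$ be the kernel of reduction modulo $\sqrt{-7}$. We quote the following from \cite[\S\S2--4]{Dz}: the group $\Gam'$ is neat and has index $336$ in $\Gam$, and the smooth toroidal compactification $(X,D)$ of $\B^2/\Gam'$ has
\begin{equation}\label{eq:Chern}
e(X)=48,\qquad K_X^2=-24.
\end{equation}
(The first value reflects Holzapfel's formula \cite[Thm.\ 5A.4.7]{HolB}, by which $\B^2/\Gam$ has orbifold Euler number $\frac17$.) By \eqref{eq:BMY}, $K_X\cdot D=144+24=168$. By Noether's formula, $\chi(\cO_X)=2$.

The stabilizer in $\Gam$ of the cusp $[1:0:0]$ consists of the matrices $\mathrm{diag}(\epsilon,1,\epsilon)\,n(t,s)$, where $\epsilon=\pm1$ and
\[
n(t,s)=\begin{pmatrix}1&-\bar t&s\\0&1&t\\0&0&1\end{pmatrix},\qquad t,s\in\cO_7,\quad s+\bar s=-|t|^2.
\]
Every $t\in\cO_7$ occurs, since the trace is surjective. Moreover $2s\equiv-t^2\bmod\sqrt{-7}$, so such a matrix lies in $\Gam'$ exactly when $\epsilon=1$ and $t\in\sqrt{-7}\,\cO_7$. The cusp stabilizer thus has image of order $14$ in $G=\Gam/\Gam'$. Hence $D$ has $336/14=24$ components, which $G$ permutes transitively. The component $D_0$ at our cusp is $\C/\sqrt{-7}\,\cO_7$, and $n(t,s)$ acts on it as translation by $t$. We conclude that
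\begin{equation}\label{eq:Seven}
K_X\cdot D_0=168/24=7,\quad\text{and a subgroup }\Z/7\subset G\text{ acts freely on }D_0.
\end{equation}

Since $\chi(\cO_X)=2$, we have $p_g(X)>0$. So there is a unique minimal model $\pi:X\to S$, and $K_S$ is nef. Write
\[
K_X=N+B,\qquad N=\pi^*K_S,
\]
where $B$ is effective and supported on the whole exceptional locus. The divisor $B$ is $G$-invariant, and it is nonzero because $K_X^2<0$. Its components are rational, so none of them is in $D$, but each of them meets $D$. By transitivity, $B\cdot D_0>0$.

The restriction of $B$ to $D_0$ is an effective divisor invariant under a free action of $\Z/7$, so its degree is a multiple of $7$. As $N\cdot D_0\ge0$, it follows from \eqref{eq:Seven} that $B\cdot D_0=7$ and $N\cdot D_0=0$. By transitivity again, $N\cdot D=0$.

Suppose that $K_S^2>0$. The curve $C=\pi(D_0)$ has $K_S\cdot C=0$, so $C^2<0$ by the Hodge index theorem. Adjunction then makes $C$ rational, which is absurd. Hence $K_S^2=0$, and
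\[
N^2=0=N\cdot(K_X+D),\qquad(K_X+D)^2>0.
\]
The Hodge index theorem now shows that $N$ is numerically trivial. A minimal surface with numerically trivial canonical class and $\chi(\cO_S)=2$ is a K3 surface. Since $K_X^2=-24$, the map $\pi$ is a composition of $24$ blowups. This proves (1). \qed

\subsection{Ruled surfaces}\label{ssec:Ruled}

Let $W\to X(6)$ be the elliptic modular surface of level six \cite{Shi}. The base has genus one, and the singular fibers are twelve hexagons (type $I_6$). Thus $e(W)=72$ and $K_W$ is numerically six times a fiber. The $36$ sections of order dividing six are disjoint, each has self-intersection $-6$, and every component of every fiber meets one of them. If $T$ denotes their union, then
\[
(K_W+T)^2=216=3e(W),
\]
and $K_W+T$ is positive on every curve not contained in $T$. So $(W,T)$ satisfies the hypotheses of Theorem \ref{thm:Unif} (cf.\ \cite{Liv}).

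The group $\mathrm{SL}_2(\Z/6)$ acts on $(W,T)$, and $-1$ acts as the fiberwise inversion $\iota$. The key observation is that \emph{all fixed points of $\iota$ lie on $T$}. On the smooth locus of any fiber, which is an elliptic curve or $\C^*\times\Z/6$, the involution has four fixed points. These are the points on the four sections of order dividing two. On a hexagon, $\iota$ sends the node between components $j$ and $j+1$ to the node between components $-j-1$ and $-j$. Since $2j+1\not\equiv0\bmod6$, no node is fixed.

Therefore $W/\iota$ is smooth, the image of $T$ is a disjoint union of smooth elliptic curves, and the general fiber of $W/\iota\to X(6)$ is $\pp^1$.

We can reduce the volume further. Let $\Delta$ be the commutator subgroup of $\mathrm{PSL}_2(\Z)$. It is torsion-free of index six, it has a single cusp, of width six, and it contains the principal congruence subgroup of level six with index $12$. All cusps of $X(6)$ also have width six. Hence the image of $\Delta$ in $\mathrm{SL}_2(\Z/6)/\{\pm1\}$ is a group of order $12$ acting freely on $X(6)$, and so it acts freely on $W/\iota$.

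Let $Z$ be the quotient of $W/\iota$ by this group, and let $D$ be the image of $T$. Then $Z$ is smooth and birationally ruled over an elliptic curve, and $D$ is a disjoint union of smooth elliptic curves. The map $W\to Z$ has degree $24$ and is ramified only along components of $T$. So $K_Z+D$ pulls back to $K_W+T$, and
\[
e(Z)=72/24=3,\qquad(K_Z+D)^2=216/24=9.
\]
Theorem \ref{thm:Unif} shows that $Z\ssm D$ is a ball quotient with smooth toroidal compactification $Z$. Pulling back by a connected \'etale cover of degree $k$ of the base gives a ruled example with Euler number $3k$, that is, with volume $8\pi^2k$. This proves (2). \qed

\section{Rational and Enriques examples}\label{sec:List}

Dividing an Abelian example by a finite group is a standard source of ball quotient orbifolds; see \cite{HolB, Kas}. To obtain manifolds, we place all the fixed points on the boundary. Let $\Pi\subset\Aut(\cA)$ have finite index, and suppose that every point of $\C^2$ with nontrivial stabilizer lies on exactly one line of $\cA$. Each point of $M(\cA,\Pi\cap\Lam)$ lies over a vertex or over a point on no line, so $\Pi/(\Pi\cap\Lam)$ acts freely on this ball quotient. The quotient is then a ball quotient birational to $\C^2/\Pi$.

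\medskip\noindent\emph{A rational example.} Take $\cA=\cH$, and let $\Pi$ be generated by $\theta\Lam$ and $x\mapsto\rho x+(\theta,0)$. The points with nontrivial stabilizer form the coset $(1,0)+\Lam$. They lie on lines $z=c$ and are not vertices. The surface $\C^2/\Pi$ is the quotient of $E\times E$ by the diagonal action of $(x,y)\mapsto(\rho x,y)$, where $E$ is the curve $y^2=x^3+1$. Its function field is generated by $y_1$, $y_2$ and $t=x_1/x_2$, subject to
\[
y_1^2-1=t^3(y_2^2-1).
\]
This is a conic over $\C(t)$ with the rational point $(1,1)$, so the surface is rational.

\medskip\noindent\emph{An Enriques example.} Take $\cA=\cG$, and let $\Pi$ be generated by $2R\times2R$ and
\[
\sigma(w,z)=(\theta-w,\ -z),\qquad\tau(w,z)=(-w,\ z+\theta).
\]
These induce commuting involutions of $A=(\C/2R)^2$. Since $\theta\notin2R$, neither $\tau$ nor $\sigma\tau$ has a fixed point on $A$. The fixed points of $\sigma$ satisfy $w\in\frac\theta2+R$ and $z\in R$. At such a point $\theta w\in1+\theta R$, while $\theta z\in\theta R$ and $w-i^kz\notin R$. So the point lies on exactly one line of $\cG$. Finally, $\tau$ acts freely on $A/\sigma$, hence on its minimal resolution, which is a K3 surface. Thus $\C^2/\Pi$ is birational to an Enriques surface.

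\begin{proof}[Proof of Theorem \ref{thm:List}]
The rational and Enriques cases were just treated. The Abelian and bielliptic cases follow from Theorems \ref{thm:Class} and \ref{thm:Types}, and the K3 and elliptic ruled cases from Theorem \ref{thm:New}. The surface $W$ of \S\ref{ssec:Ruled} is properly elliptic. Compact ball quotients are of general type, as are the neat congruence examples of \cite{Dz}.

Suppose finally that the compactification $X$ of a ball quotient $M$ is birationally ruled over a curve of genus at least two. Every component of $X\ssm M$ has geometric genus at most one, so it lies in a fiber of the ruling. The general fiber is then a complete rational curve in $M$, which is impossible.
\end{proof}

\end{document}
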